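\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Eb{\mathbb{E}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Gc{\mathcal{G}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Sharp H\"older thresholds for strong solutions of degenerate diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the H\"older classes in which the kinetic equation
$dV=b(t,V,X)dt+dW$, $dX=Vdt$ is strongly well posed. Pathwise uniqueness holds for all
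bounded drifts of class $C^\alpha$ in position and $C^\beta$ in velocity if and only if
$\alpha\ge 2/3$ or $1/\alpha+1/\beta\le 2$. In all other cases strong solutions may fail to
exist for almost every initial point. For forces that do not depend on the velocity the
sharp exponent is $1/2$. We also show that the known exponents $(2j-2)/(2j-1)$ for Kolmogorov
chains cannot be lowered. The counterexamples are built on the intrinsic geometry of the generator.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the degenerate stochastic differential equation
\begin{equation}\label{eq:sde}
 dV_t=b(t,V_t,X_t)\,dt+dW_t,\qquad dX_t=V_t\,dt,\qquad (V_0,X_0)=z\in\R^{2d},\quad t\in[0,1],
\end{equation}
where $W$ is a $d$-dimensional Brownian motion and $b$ is bounded and Borel measurable. For $b=0$
the associated Kolmogorov operator is
\[
 \tfrac12\Delta_v+Y,\qquad Y:=\langle v,\nabla_x\rangle+\partial_t .
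\]
By Girsanov's theorem, \eqref{eq:sde} has a weak solution $Z=(V,X)$ and the law of $(Z,W)$ is
unique. The question is how regular $b$ must be for $Z$ to be a function of the noise. For
non-degenerate equations boundedness is enough, by the theorems of Zvonkin \cite{Zv} and
Veretennikov \cite{Ve}. We measure regularity in the following scale.

\begin{definition}\label{def:spaces}
For $\beta=m+\theta$, with $m\in\mathbb N_0$ and $\theta\in\,]0,1]$, let $C^\beta$ be the space of
functions whose derivatives of order $0,\dots,m$ are bounded and $\theta$-H\"older continuous. For
$\alpha\in\,]0,1[$ and $\beta>0$, we write $b\in\Cc^{\alpha,\beta}$ if $b$ is Borel measurable and
\[
 \sup_{t,v}\|b(t,v,\cdot)\|_{C^\alpha}+\sup_{t,x}\|b(t,\cdot,x)\|_{C^\beta}<\infty .
\]
\end{definition}

\begin{definition}\label{def:posed}
An equation is \emph{well posed at $z$} if, for the initial point $z$, a strong solution exists on
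$[0,1]$ and pathwise uniqueness holds. It is \emph{ill posed at $z$} if, for every $T\in\,]0,1]$,
there is no strong solution on $[0,T]$ and pathwise uniqueness fails on $[0,T]$.
\end{definition}

The model case of \eqref{eq:sde} is Newton's equation with a rough force and white noise,
\begin{equation}\label{eq:newton}
 dV_t=F(t,X_t)\,dt+dW_t,\qquad dX_t=V_t\,dt .
\end{equation}
More generally, we consider chains of $n\ge2$ equations in $\R^d$,
\begin{equation}\label{eq:chain}
 dZ^1_t=b(t,Z_t)\,dt+dW_t,\qquad dZ^i_t=Z^{i-1}_t\,dt,\quad i=2,\dots,n,\qquad Z_0=z\in\R^{nd},
\end{equation}
which reduce to \eqref{eq:sde} for $n=2$.

\subsection{Main results and comparison with the literature}

Our first result settles strong well-posedness in all the classes $\Cc^{\alpha,\beta}$, including
the borderline ones.

\begin{theorem}[\bf Sharp thresholds]\label{th:main}
Let $d\ge1$, $\alpha\in\,]0,1[$ and $\beta>0$, and consider the condition
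\begin{equation}\label{eq:cond}
 \alpha\ge\frac23\qquad\text{or}\qquad \frac1\alpha+\frac1\beta\le2 .
\end{equation}
\begin{itemize}
\item[a)] If \eqref{eq:cond} holds, then \eqref{eq:sde} is well posed at every $z$, for every
$b\in\Cc^{\alpha,\beta}$.
\item[b)] If \eqref{eq:cond} fails, then there is a continuous $b\in\Cc^{\alpha,\beta}$ for which
\eqref{eq:sde} is ill posed at Lebesgue almost every $z$.
\item[c)] If \eqref{eq:cond} fails and $d\ge2$, then there is a time-independent
$b\in\Cc^{\alpha,\beta}$ for which \eqref{eq:sde} is ill posed at $z=(e_1,0)$.
\end{itemize}
\end{theorem}

Well-posedness for $\alpha>2/3$ is due to Chaudru de Raynal \cite{CdR1}. Wang and Zhang \cite{WZ}
reached $\alpha=2/3$ with an additional Dini factor. Sobolev versions, again with the exponent
$2/3$, were proved in \cite{FFPV} and \cite{Zh}. To our knowledge, it was not known whether $2/3$ is
a true threshold or a limitation of Zvonkin's method. The counterexamples in \cite{CdR2} and
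\cite{CdRM} address a different question. They put a Peano-type term in a degenerate component
and destroy uniqueness in law, below the exponent $1/3$ when $n=2$. That cannot happen for
\eqref{eq:sde}. Part b) is closer to Tsirelson's example \cite{Ts}, but here the drift is Markovian
and H\"older continuous in space.

Thus $2/3$ is optimal for $\beta\le2$ and can be lowered for $\beta>2$. The second result treats
the limiting case of equation \eqref{eq:newton}.

\begin{theorem}[\bf Newton's equation]\label{th:newton}
Let $d\ge1$.
\begin{itemize}
\item[a)] Let $F$ be bounded and Borel measurable, and assume that for some constant $C_F$
\begin{equation}\label{eq:besov}
 \int_{|x-x_0|<R}|F(t,x+y)-F(t,x)|^2dx\le C_F|y|R^{d-1},\qquad |y|\le R\le1,\quad t\in[0,1],\quad x_0\in\R^d .
\end{equation}
Then \eqref{eq:newton} is well posed at every $z$. This applies whenever
$\sup_t\|F(t,\cdot)\|_{C^{1/2}}<\infty$.
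\item[b)] There is an $F$, of class $C^\alpha$ in $(t,x)$ for all $\alpha<1/2$, for which
\eqref{eq:newton} is ill posed at almost every $z$.
\item[c)] If $d\ge2$, there is a time-independent $F$, of class $C^\alpha$ for all $\alpha<1/2$,
for which \eqref{eq:newton} is ill posed at $z=(e_1,0)$.
\end{itemize}
\end{theorem}

Condition \eqref{eq:besov} also allows $F$ to jump across a Lipschitz graph. In the absence of noise,
Champagnat and Jabin \cite{CJ} proved well-posedness for almost every initial point when the
force is in $H^{3/4}\cap L^\infty$, and pointed out an obstruction to their estimates below half a
derivative.

For chains, Chaudru de Raynal, Honor\'e and Menozzi \cite{CHM} proved strong well-posedness when,
for each $j$, the drift is H\"older continuous in $z_j$ with exponent larger than $(2j-2)/(2j-1)$.
Our third result shows that none of these exponents can be lowered, even if the drift is Lipschitz
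continuous in all the other space variables.

\begin{theorem}[\bf Chains]\label{th:chain}
Let $d\ge1$ and $2\le j\le n$. There is a bounded continuous $b=b(t,z_1,\dots,z_j)$ such that:
\begin{itemize}
\item[i)] for $i\le j$ and every $\theta<\frac{2j-2}{2i-1}$, $b$ is of class $C^\theta$ in $z_i$,
uniformly in the other variables;
\item[ii)] equation \eqref{eq:chain} is ill posed at almost every $z$.
\end{itemize}
\end{theorem}

The counterexamples start from the idea behind the intrinsic It\^o formula of Lanconelli,
Pagliarani and Pascucci \cite{LPP}. The displacement of the process should be measured from the
integral curve of $Y$, and in a time $\tau$ it is then only of order $\tau^{1/2}$ in $v$ and
$\tau^{3/2}$ in $x$. Hence a function that is regular in this intrinsic sense varies slowly along
the paths, however fast it oscillates in the Euclidean sense. In \cite{LPP} this controls the
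remainder of the intrinsic Taylor formula of \cite{PPP}. We use it to build forces that the noise
averages out as slowly as possible.

Here is the heuristic computation. Tile the phase space with boxes of sides $\tau^\gamma$ in $v$ and
$\tau^{1+\gamma}$ in $x$, and let them move along $Y$ for a time $\tau$. If $\gamma\le1/2$, a
solution stays near its box during that time. Put a force $\pm A$ on each box, with independent
signs that are renewed at each time step. Two solutions in distant boxes receive independent kicks of
size $A\tau$, which add up to $A\tau^{1/2}$ in unit time. This exceeds the width $\tau^{1+\gamma}$ as soon
as $A\gg\tau^{\gamma+1/2}$. The borderline amplitude corresponds to
\begin{equation}\label{eq:curve}
 \alpha_\gamma=\frac{2\gamma+1}{2\gamma+2},\qquad \beta_\gamma=\frac{2\gamma+1}{2\gamma},\qquad
 \frac1{\alpha_\gamma}+\frac1{\beta_\gamma}=2,\qquad 0\le\gamma\le\frac12 .
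\end{equation}
This is the curved part of the boundary of the region \eqref{eq:cond}. It ends at $(2/3,2)$, where
the boxes are exactly the intrinsic ones.

The use of a random multiscale drift with central limit scaling to disprove pathwise uniqueness
is due to Hess-Childs and Rowan \cite{HR}, who treated first-order equations with additive
Brownian or fractional noise. The diffusion of the velocity in a random force field is the
stochastic acceleration of \cite{KP}. We add two ingredients: the boxes adapted to $Y$, and an
alternation of short bursts of force with long free flights, which keeps the two solutions apart even
for $d=1$.

For uniqueness below $2/3$ we estimate $\nabla_xb$ integrated along the paths, in the spirit of
\cite{Da} and \cite{CG}. The estimate is a dual form of the velocity averaging lemma of
\cite{GLPS}, transferred to small times by the intrinsic dilations. The endpoint $\alpha=2/3$
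requires only a refinement of the last step in the method of \cite{CdR1} and \cite{WZ}. We do not
determine the thresholds for time-independent drifts in dimension $d=1$, nor the borderline cases
for $n\ge3$.

Section \ref{sec:prel} introduces the boxes and a criterion for ill-posedness. Section \ref{sec:ill}
contains all the counterexamples, and Section \ref{sec:uniq} the uniqueness results. Appendix
\ref{app:mart} gives a small ball estimate for martingales, and Appendix \ref{app:semi} some bounds
for the Kolmogorov semigroup.

\section{Preliminaries: intrinsic boxes and instability}\label{sec:prel}

In Sections \ref{sec:prel} and \ref{sec:ill}, $|\cdot|$ is the maximum norm. Let $B$ be the
$n\times n$ matrix with $(Bz)_1=0$ and $(Bz)_i=z_{i-1}$ for $i\ge2$, and set
$Y=\langle Bz,\nabla_z\rangle+\partial_t$. For $\ell,\tau>0$, the matrix
$\Lambda=\ell\,\mathrm{diag}(1,\tau,\dots,\tau^{n-1})$ satisfies
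\begin{equation}\label{eq:conj}
 \Lambda^{-1}e^{u\tau B}=e^{uB}\Lambda^{-1},\qquad u\in\R .
\end{equation}

\begin{lemma}\label{lem:box}
Let $Z,\bar Z:[s,s+\tau]\to\R^n$ be continuous paths with $Z_s=\bar Z_s$, such that
$\dot Z^i=Z^{i-1}$ and $\dot{\bar Z}{}^i=\bar Z^{i-1}$ for $i\ge2$. Then
\[
 \sup_t|\Lambda^{-1}(Z_t-\bar Z_t)|\le\ell^{-1}\sup_t|Z^1_t-\bar Z^1_t| .
\]
\end{lemma}

\begin{proof}
The $i$-th component of $Z-\bar Z$ is the $(i-1)$-fold integral of the first one.
\end{proof}

For $\bar Z_t=e^{(t-s)B}Z_s$ and $\ell=\tau^{1/2}$, this is a pathwise form of the intrinsic
displacement estimate of \cite{LPP}. The next lemma combines a standard compactness argument with the
dual Yamada--Watanabe argument (see \cite{Ch}).

\begin{lemma}\label{lem:soft}
Let $b$ be bounded and continuous. Let $b^K$ be continuous drifts, Lipschitz in space, that converge
uniformly to $b$, and let $z^K\to z$. Denote by $Z^K$ and $\tilde Z^K$ the solutions of
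\eqref{eq:chain} with drift $b^K$, the same noise $W$, and initial points $z$ and $z^K$. If
\begin{equation}\label{eq:theta}
 \Theta_T:=\inf_{\delta>0}\,\liminf_{K\to\infty}P\Big(\sup_{t\le T}|Z^K_t-\tilde Z^K_t|<\delta\Big)=0
\end{equation}
for every rational $T\in\,]0,1]$, then \eqref{eq:chain} with drift $b$ is ill posed at $z$.
\end{lemma}

\begin{proof}
Since $\Theta_T$ is non-increasing in $T$, it vanishes for all $T\in\,]0,1]$. Fix $T$. There are
$\delta>0$ and a subsequence along which $P(\sup_{t\le T}|Z^K_t-\tilde Z^K_t|\ge\delta)\ge1/2$. The
drifts are uniformly bounded, so the laws of $(Z^K,\tilde Z^K,W)$ are tight. Let $(Z,\tilde Z,W)$
be a limit in law along a further subsequence.

For each $t$, the increments of $W$ after $t$ are independent of the triple up to time $t$, because
this property passes to the limit. By the continuity of $b$, both $Z$ and $\tilde Z$ solve
\eqref{eq:chain} from $z$. By the portmanteau theorem, $\sup_{t\le T}|Z_t-\tilde Z_t|\ge\delta$ with
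probability at least $1/2$. So pathwise uniqueness fails on $[0,T]$.

Suppose that $\Psi(W)$ is a strong solution on $[0,T]$. The joint law of solution and noise is
unique by Girsanov's theorem. Hence $Z=\Psi(W)=\tilde Z$ almost surely, a contradiction.
\end{proof}

\section{Random forces and non-existence of strong solutions}\label{sec:ill}

We first take $d=1$, and fix $n\ge2$ and $\gamma\in[0,1/2]$.

\begin{notation}\label{not:par}
Set $\lambda=12^{-n}/64$ and $a=2n+16/\lambda$. For $k\ge1$ let
\begin{gather*}
 t_k=1/k,\qquad \tau_k=4^{-k},\qquad N_k=\lfloor k^{-2a}\tau_k^{-1}\rfloor,\qquad s_{k,m}=t_k+m\tau_k,\\
 \Lambda_k=k\tau_k^\gamma\,\mathrm{diag}(1,\tau_k,\dots,\tau_k^{n-1}),\qquad
 A_k=k^{3a}\tau_k^{\gamma+n-3/2},\qquad \sigma_k=k^{2a}\tau_k^{\gamma+n-1}.
\end{gather*}
For $k\ge2$, \emph{stage $k$} is the interval $[t_k,t_{k-1}]$, whose length exceeds $k^{-2}$. Its
\emph{burst} is the initial part $[t_k,s_{k,N_k}]$, whose length is at most $k^{-2a}$.
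\end{notation}

Choose a non-negative $\chi_0\in C_0^\infty(]-3/4,3/4[)$ with $\sum_{j\in\Zb}\chi_0(\cdot-j)=1$,
and set $\chi(y)=\prod_i\chi_0(y_i)$. The matrix $e^{uB}$ is lower triangular with unit diagonal.
Summing over $q_n,q_{n-1},\dots,q_1$, in this order, we get
\begin{equation}\label{eq:partition}
 \sum_{q\in\Zb^n}\chi(y-e^{uB}q)=1,\qquad y\in\R^n,\ u\in\R,
\end{equation}
with at most $2^n$ non-zero terms. Choose also a non-negative $\psi\in C_0^\infty(]0,1[)$ with
integral $1$.

Let $\omega=(\omega_{k,m,q})$ be independent symmetric signs. Their law and expectation are denoted
by $\Pb$ and $\Eb$, while $P$ and $E$ refer to $W$. For $(t,z)\in\R\times\R^n$ define
\begin{gather*}
 \Phi_{k,m}(u,y)=\psi(u)\sum_{q\in\Zb^n}\omega_{k,m,q}\,\chi(y-e^{uB}q),\qquad
 b_k(t,z)=A_k\sum_{m=0}^{N_k-1}\Phi_{k,m}\Big(\frac{t-s_{k,m}}{\tau_k},\Lambda_k^{-1}z\Big),\\
 b^K=\sum_{k=2}^Kb_k,\qquad b^\omega=\sum_{k=2}^\infty b_k .
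\end{gather*}
The function $b_k$ is smooth and vanishes outside the burst of stage $k$.

\begin{lemma}\label{lem:reg}
The series defining $b^\omega$ converges uniformly in $(\omega,t,z)$. Moreover, for every $\omega$:
\begin{itemize}
\item[i)] $b^\omega$ is of class $C^\theta$ in $z_i$, uniformly in the other variables, if
$\theta(\gamma+i-1)<\gamma+n-3/2$;
\item[ii)] if $n=2$ and $\theta(\gamma+1)<\gamma+1/2$, then $b^\omega$ is of class $C^\theta$ in $t$,
uniformly on $\{|z_1|\le1\}$;
\item[iii)] if $n=2$ and $\gamma=0$, then $b_k(t,z_1,z_2)=b_k(t,0,z_2)$ for $|z_1|\le k/4$.
\end{itemize}
\end{lemma}

The main estimate holds for each fixed path of the noise. We state it for a slightly more general
system, which will also give the time-independent examples. Let $T\in\,]0,1]$, and let
$w:[0,T]\to\R$ and $\rho:[0,T]\to[1/2,2]$ be deterministic functions such that
\begin{equation}\label{eq:levy}
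 |w_t-w_s|+|\rho_t-\rho_s|\le C_0\sqrt{|t-s|\log(e/|t-s|)}
\end{equation}
for some $C_0$. Consider
\begin{equation}\label{eq:system}
 Z^1_t=w_t+\rho_tS_t,\qquad S_t=\int_0^t\rho_s\,b^K(s,Z_s)\,ds,\qquad \dot Z^i_t=Z^{i-1}_t,\quad i=2,\dots,n .
\end{equation}
For $\rho=1$ and $w=z_1+W$ this is \eqref{eq:chain}, and \eqref{eq:levy} holds almost surely by
L\'evy's modulus of continuity.

\begin{proposition}[\bf Separation]\label{prop:sep}
Let $z\in\R^n$ with $z_1=w_0$. Let $Z^K$ and $\tilde Z^K$ solve \eqref{eq:system} with initial
points $z$ and $z+\sigma_Ke_n$. There is $k_0$ such that
\[
 \Pb\big(|Z^{K}_{t_k}-\tilde Z^{K}_{t_k}|<k^{-a}\sigma_k\big)\le\frac{66}k,\qquad K\ge k\ge k_0 .
\]
\end{proposition}

\subsection{Proofs}

We prove Lemma \ref{lem:reg} and Proposition \ref{prop:sep}, and then deduce the counterexamples.

\subsubsection{Proof of Lemma \ref{lem:reg}}

By \eqref{eq:conj}, in the variables $(u,y)$ the field $Y$ becomes
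$\tau_k^{-1}(\partial_u+\langle By,\nabla_y\rangle)$. The operator in parentheses maps
$\chi(y-e^{uB}q)$ to $\chi_1(y-e^{uB}q)$, where $\chi_1(y)=\langle By,\nabla\chi(y)\rangle$.
Therefore
\begin{equation}\label{eq:der}
 |Y^l\partial_{z_i}^jb_k|\le C_{l,j}\,A_k\,\tau_k^{-l-j(\gamma+i-1)},\qquad l,j\ge0 .
\end{equation}
Since $A_k\le k^{3a}2^{-k}$, the series converges uniformly. By interpolation, the $C^\theta$ norm of
$b_k$ in $z_i$ is at most $CA_k\tau_k^{-\theta(\gamma+i-1)}$, which is summable under the condition
in i). If $n=2$ and $|z_1|\le1$, then
$|\partial_tb_k|\le|Yb_k|+|\partial_{z_2}b_k|\le CA_k\tau_k^{-1-\gamma}$, and ii) follows in the same
way. In case iii), the factor $\chi_0(z_1/k-q_1)$ equals $1$ for $q_1=0$ and $0$ otherwise. \qed

\begin{remark}
For $n=2$ and $\gamma=1/2$, \eqref{eq:der} shows that $b^\omega$ belongs to the intrinsic H\"older
space $C^{1,\theta}_B$ of \cite{PPP} and \cite{LPP} for every $\theta<1$. The exponent $2/3$ thus
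corresponds to intrinsic regularity of order two.
\end{remark}

\subsubsection{Proof of Proposition \ref{prop:sep}}

We drop the superscript $K$ and set
\[
 \eta=S-\tilde S,\qquad \zeta=(\eta,\,Z^2-\tilde Z^2,\dots,Z^n-\tilde Z^n).
\]
Then $\dot\zeta^2=\rho\eta$ and $\dot\zeta^i=\zeta^{i-1}$ for $i\ge3$. Consider the events
\[
 D_k=\big\{|\zeta_{t_k}|\le k\sigma_k,\ \ |\zeta^n_{t_k}|\ge k^{-a}\sigma_k\big\}.
\]
Since $b^K$ vanishes before $t_K$, we have $\zeta_{t_K}=-\sigma_Ke_n$, so $D_K$ always holds. As
$\sum_{j>k}j^{-2}\le1/k$, it is enough to prove that
\begin{equation}\label{eq:stage}
 \Pb(D_k\setminus D_{k-1})\le66\,k^{-2}
\end{equation}
for all large $k\le K$. Below, the constants $C$ and the meaning of ``large'' do not depend on $K$ or
$\omega$. We omit the index $k$ from $\tau,N,\Lambda,A,\sigma$ and $s_{k,m}$. For large $k$,
\begin{equation}\label{eq:sizes}
 A\le k^{3a}2^{-k},\qquad A\tau^{1/2}=k^a\sigma,\qquad \sigma/2\le A\tau\sqrt N\le\sigma,\qquad
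 \Lambda_{nn}=k^{1-2a}\sigma .
\end{equation}
Let $\Gc_m$ be generated by the signs $\omega_{k',m',q}$ with $k'>k$, or with $k'=k$ and $m'<m$.
Both solutions, up to time $s_m$, are $\Gc_m$-measurable. In particular $D_k\in\Gc_0$.

\medskip\noindent\emph{Step 1: a single kick.}
Fix $m<N$ and write $s=s_m$. On $[s,s+\tau]$, let $\bar Z$ be the continuation of $Z$ without force:
\[
 \bar Z_s=Z_s,\qquad \bar Z^1_t=w_t+\rho_tS_s,\qquad \dot{\bar Z}{}^i=\bar Z^{i-1},\quad i\ge2 .
\]
Since $|S|\le C$, condition \eqref{eq:levy} gives $|\bar Z^1_t-Z^1_s|\le C\sqrt{k\tau}$. Also
$|Z^1_t-\bar Z^1_t|\le CA\tau$. We apply Lemma \ref{lem:box} twice, with
$\ell=k\tau^\gamma\ge k\tau^{1/2}$, and obtain for large $k$
\begin{equation}\label{eq:confine}
 \big|\Lambda^{-1}(\bar Z_t-e^{(t-s)B}Z_s)\big|\le Ck^{-1/2}\le1,\qquad
 \big|\Lambda^{-1}(Z_t-\bar Z_t)\big|\le CA\tau^{1/2}.
\end{equation}
The functions $\Phi_{k,m}$ are uniformly Lipschitz in $y$. So the second bound yields
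\begin{equation}\label{eq:kick}
 \Big|S_{s+\tau}-S_s-A\tau\sum_q\omega_{k,m,q}\,c_q\Big|\le CA^2\tau^{3/2},\qquad
 c_q:=\int_0^1\rho_{s+u\tau}\,\psi(u)\,\chi\big(\Lambda^{-1}\bar Z_{s+u\tau}-e^{uB}q\big)du .
\end{equation}
The $c_q$ are non-negative and $\Gc_m$-measurable, and $1/2\le\sum_qc_q\le2$ by
\eqref{eq:partition}.

If $c_q\ne0$, then \eqref{eq:conj} and the first bound in \eqref{eq:confine} give
$|e^{uB}(\Lambda^{-1}Z_s-q)|\le2$ for some $u\in[0,1]$. Hence
\begin{equation}\label{eq:support}
 |\Lambda^{-1}Z_s-q|\le2e<6 .
\end{equation}
So at most $12^n$ of the $c_q$ are non-zero, and $\sum_qc_q^2\ge12^{-n}/4$. Define $\tilde c_q$ in
the same way from $\tilde Z$, and set
\[
 \Delta_m=\frac14\sum_q\omega_{k,m,q}(c_q-\tilde c_q),\qquad M_m=\sum_{j<m}\Delta_j .
\]
Then $|\Delta_m|\le1$ and $\Eb[\Delta_m\mid\Gc_m]=0$. If $|\zeta^n_{s_m}|\ge12\Lambda_{nn}$, then
$c_q\tilde c_q=0$ for all $q$ by \eqref{eq:support}. Consequently
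\begin{equation}\label{eq:var}
 \Eb[\Delta_m^2\mid\Gc_m]\ge\frac1{16}\sum_qc_q^2\ge\lambda\qquad\text{on }\{|\zeta^n_{s_m}|\ge12k^{1-2a}\sigma\}.
\end{equation}

We now sum \eqref{eq:kick} over the steps. There are at most $\tau^{-1}$ of them, and an incomplete
step contributes at most $CA\tau$. By \eqref{eq:sizes}, for large $k$,
\begin{equation}\label{eq:approx}
 |\eta_t-\eta_{t_k}-4A\tau M_m|\le CA^2\tau^{1/2}+CA\tau\le Ck^{4a}2^{-k}\sigma\le k^{-2a}\sigma .
\end{equation}
This holds for $t\in[s_m,s_{m+1}]$ if $m<N$, and for $t\in[s_N,t_{k-1}]$ if $m=N$.

\medskip\noindent\emph{Step 2: the solutions stay apart during the burst.}
Let $U=\{\max_{m\le N}|M_m|\le k\sqrt N/8\}$. Doob's inequality gives $\Pb(U^c)\le64k^{-2}$. We work
on $D_k\cap U$.

By \eqref{eq:sizes} and \eqref{eq:approx}, $|\eta_t-\eta_{t_k}|\le k\sigma$ throughout the stage. We
have $|\dot\zeta^i|\le2|\zeta^{i-1}|$ for $i\ge2$, and the stage has length at most $1/4$. Induction
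on $i$ then gives
\begin{equation}\label{eq:upper}
 |\zeta_t|\le2k\sigma\le(k-1)\sigma_{k-1},\qquad t\in[t_k,t_{k-1}].
\end{equation}
The last inequality holds for large $k$ because $\sigma_{k-1}/\sigma_k\to4^{\gamma+n-1}\ge4$. Since
the burst has length at most $k^{-2a}$, during the burst we have
\[
 |\zeta^n_t|\ge k^{-a}\sigma-4k^{1-2a}\sigma\ge12k^{1-2a}\sigma .
\]
Thus, on $D_k\cap U$, the lower bound in \eqref{eq:var} holds for all $m<N$.

\medskip\noindent\emph{Step 3: the free flight.}
Let $g(t)=\rho_t(t_{k-1}-t)^{n-2}/(n-2)!$. Then $0\le g\le2$ on the stage, and
\[
 \bar g:=\int_{t_k}^{t_{k-1}}g(t)\,dt\ge\frac{k^{2-2n}}{2(n-1)!}.
\]
Integrating the equations for $\zeta^2,\dots,\zeta^n$, we find a $\Gc_0$-measurable $\zeta_*$ such that
\[
 \zeta^n_{t_{k-1}}=\zeta_*+\int_{t_k}^{t_{k-1}}g(t)(\eta_t-\eta_{t_k})\,dt .
\]
On $D_k\cap U$, the quantity $|\eta_t-\eta_{t_k}-4A\tau M_N|$ is at most $2k\sigma$ during the burst,
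and at most $k^{-2a}\sigma$ after it. Therefore
\[
 \big|\zeta^n_{t_{k-1}}-\zeta_*-4A\tau\bar gM_N\big|\le6k^{1-2a}\sigma .
\]
Suppose in addition that $D_{k-1}$ fails. By \eqref{eq:upper}, this means that
$|\zeta^n_{t_{k-1}}|<(k-1)^{-a}\sigma_{k-1}\le4^nk^{-a}\sigma$. Setting
$c=-\zeta_*/(4A\tau\bar g)$ and using \eqref{eq:sizes}, we obtain for large $k$
\[
 |M_N-c|\le Ck^{2n-2-a}\sqrt N\le\eps\sqrt N,\qquad \eps:=k^{2n-a}=k^{-16/\lambda}.
\]
Here $c$ is $\Gc_0$-measurable, and $\eps^2N\ge2$ for large $k$. By Step 2 and Lemma \ref{lem:small},
\[
 \Pb\big((D_k\cap U)\setminus D_{k-1}\big)\le2\eps^{\lambda/8}=2k^{-2}.
\]
Adding $\Pb(U^c)$ gives \eqref{eq:stage}. \qed

\subsubsection{Proof of Theorem \ref{th:chain} and of Parts b), c) of Theorems \ref{th:main} and \ref{th:newton}}

Fix $z\in\R^n$. Let $Z^K,\tilde Z^K$ be as in Lemma \ref{lem:soft}, with the drifts $b^K$ defined
above and $z^K=z+\sigma_Ke_n$. By Proposition \ref{prop:sep} with $\rho=1$, for almost every Brownian
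path and every $T\in\,]0,1]$,
\begin{equation}\label{eq:quenched}
 \lim_{\delta\to0^+}\limsup_{K\to\infty}\Pb\Big(\sup_{t\le T}|Z^K_t-\tilde Z^K_t|<\delta\Big)=0 .
\end{equation}
By Fubini's theorem and Fatou's lemma, the quantity in \eqref{eq:theta} satisfies
\[
 \Eb[\Theta_T]\le\inf_{\delta>0}E\Big[\limsup_{K\to\infty}\Pb\Big(\sup_{t\le T}|Z^K_t-\tilde Z^K_t|<\delta\Big)\Big]=0 .
\]
Now $\Theta_T$ is jointly measurable in $(\omega,z)$. So for almost every $\omega$ it vanishes for
almost every $z$ and all rational $T$. Fix such an $\omega$. By Lemma \ref{lem:soft}, equation
\eqref{eq:chain} with drift $b^\omega$ is ill posed at almost every $z$.

This argument uses only \eqref{eq:quenched}. That property persists if we add coordinates without
drift, or further equations at the end of the chain. It is therefore enough to verify it in the
smallest dimension and for the shortest chain.

\medskip\noindent\underline{Theorem \ref{th:chain}.}
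Take $n=j$ and $\gamma=1/2$. Lemma \ref{lem:reg}-i) gives the stated regularity.

\medskip\noindent\underline{Theorem \ref{th:main}, Part b).}
Take $n=2$ and $Z=(V,X)$. By Lemma \ref{lem:reg}-i), $b^\omega\in\Cc^{\alpha,\beta}$ if
$\alpha<\alpha_\gamma$ and $\beta<\beta_\gamma$, in the notation \eqref{eq:curve} with
$\beta_0=\infty$. Assume that $\alpha<2/3$ and $1/\alpha+1/\beta>2$. If $\alpha<1/2$, take $\gamma=0$.
Otherwise choose $\gamma\in\,]0,1/2[$ with $\alpha_\gamma$ slightly larger than $\alpha$. Then
$1/\beta_\gamma=2-1/\alpha_\gamma<1/\beta$, as required.

\medskip\noindent\underline{Theorem \ref{th:newton}, Part b).}
Take $n=2$, $\gamma=0$, $F(t,x)=b^\omega(t,0,x)$ and $F^K(t,x)=b^K(t,0,x)$. The regularity of $F$
follows from Lemma \ref{lem:reg}-i),ii). For a fixed Brownian path, the velocities are bounded
uniformly in $K$ and $\omega$. By Lemma \ref{lem:reg}-iii), the solutions with drifts $F^K$ and $b^K$
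then coincide on $[0,t_k]$ for all large $k$, independently of $K$ and $\omega$. So Proposition
\ref{prop:sep} gives \eqref{eq:quenched} for $F^K$.

\medskip\noindent\underline{Parts c).}
Let $d=2$ and choose $\gamma$ as in the corresponding Part b). We use the first position coordinate
as a clock. Let $\vartheta\in C_0^\infty(\{|v-e_1|<1/2\})$ be equal to $1$ for $|v-e_1|\le1/4$, and set
\[
 \hat b(v,x)=\vartheta(v)\,b^\omega\Big(x_1,\frac{v_2}{v_1},x_2\Big)e_2,\qquad
 \hat F(x)=b^\omega(x_1,0,x_2)\,e_2 .
\]
These drifts have the required regularity by Lemma \ref{lem:reg}-i),ii). Replacing $b^\omega$ with
$b^K$ gives Lipschitz approximations $\hat b^K$ and $\hat F^K$. We take the initial points $(e_1,0)$
and $(e_1,\sigma_Ke_2)$.

Fix $T$ and a Brownian path that satisfies L\'evy's modulus of continuity. There is $T'\in\,]0,T]$,
independent of $K$ and $\omega$, such that $|V_t-e_1|\le1/4$ on $[0,T']$ for both solutions. The
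components $V^1=1+W^1$ and $X^1$ are the same for both solutions and do not depend on $K$ or $\omega$.
Moreover, $s=X^1_t$ is a bi-Lipschitz change of time on $[0,T']$. As functions of $s$, set
\[
 \rho=1/V^1,\qquad w=W^2/V^1,\qquad S=V^2-W^2,\qquad Z=(V^2/V^1,\,X^2).
\]
Then $\rho\in[1/2,2]$ and \eqref{eq:levy} holds. Since $dt=\rho\,ds$, the equation with drift
$\hat b^K$ becomes \eqref{eq:system}. By Lemma \ref{lem:reg}-iii), the same is true for $\hat F^K$ on
$\{s\le t_k\}$, for large $k$. As $Z$ is a Lipschitz function of $(V,X)$ on $\{|v-e_1|\le1/4\}$,
Proposition \ref{prop:sep} gives \eqref{eq:quenched} for $(V,X)$. Hence $\Eb[\Theta_T]=0$ at
$z=(e_1,0)$, and Lemma \ref{lem:soft} applies for almost every $\omega$. \qed

\section{Pathwise uniqueness}\label{sec:uniq}

Here we prove Part a) of Theorems \ref{th:main} and \ref{th:newton}. By weak existence and the
Yamada--Watanabe theorem, only pathwise uniqueness has to be shown. From now on $|\cdot|$ is the
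Euclidean norm. Let $Z=(V,X)$ and $\tilde Z=(\tilde V,\tilde X)$ solve \eqref{eq:sde} on the same
filtered space, with the same $W$ and $z$. The differences
\[
 \xi=X-\tilde X,\qquad \eta=V-\tilde V=\dot\xi
\]
are bounded by a deterministic constant.

\subsection{Proof of Theorem \ref{th:main}, Part a), for $\alpha\ge2/3$}

We may assume that $\alpha=2/3$ and $\beta\le2/3$. Let $(\mathbf T_s)$ be the semigroup of
\eqref{eq:sde} with $b=0$. For $f\in\Cc^{2/3,\beta}$ and $t\le T$, set
\[
 u_f(t,\cdot)=\int_t^T\mathbf T_{s-t}f(s,\cdot)\,ds .
\]
The space $\Cc^{2/3,\beta}$ is an algebra. By \eqref{eq:semi1}, for small $T$ the map
$f\mapsto b+(\nabla_vu_f)\,b$ is a contraction of this space over $[0,T]$. Let $f$ be its fixed point
and $u=u_f$. By Lemma \ref{lem:semi}, $\nabla_xu$, $\nabla_vu$ and $\nabla^2_vu$ are bounded and
continuous in space. After decreasing $T$, we have $|\nabla_xu|+|\nabla_vu|\le1/2$. The same lemma gives
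\begin{equation}\label{eq:loglip}
 |\nabla_vu(t,v,x+y)-\nabla_vu(t,v,x)|\le C\int_0^1\min\big\{s^{-1/2}|y|^{2/3},s^{-1}|y|\big\}ds
 \le C|y|\log\big(e+|y|^{-1}\big).
\end{equation}
For every $N\ge1$ the right-hand side is at most $C(N|y|+e^{-N/2})$, as one sees by distinguishing
$|y|\ge e^{-N}$ from $|y|<e^{-N}$.

The function $u$ is absolutely continuous in time and solves
$\frac12\Delta_vu+Yu+(\nabla_vu)\,b=-b$. Mollifying in space justifies It\^o's formula, which gives
\[
 M_t:=\eta_t+u(t,Z_t)-u(t,\tilde Z_t)=\int_0^t\big(\nabla_vu(s,Z_s)-\nabla_vu(s,\tilde Z_s)\big)dW_s .
\]
We have $|\eta|\le2|M|+|\xi|$, and hence $|\xi_t|\le C\int_0^t|M_s|ds$. By It\^o's isometry and
\eqref{eq:loglip},
\[
 E|M_t|^2\le C\int_0^t\big(e^{-N}+E|M_s|^2+N^2E|\xi_s|^2\big)ds .
\]
For $\mu>0$ let $Q=\sup_{t\le T}e^{-2\mu t}E|M_t|^2$, which is finite. Minkowski's inequality gives
$E|\xi_s|^2\le C\mu^{-2}e^{2\mu s}Q$. Therefore
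\[
 Q\le Ce^{-N}+C\big(\mu^{-1}+N^2\mu^{-3}\big)Q .
\]
Take $\mu=N^{3/4}$. For large $N$ the last term can be absorbed, and
$E|M_t|^2\le C\exp(-N+2N^{3/4})$. Letting $N\to\infty$, we get $M=\xi=\eta=0$ on $[0,T]$. Since $T$
depends only on $d$, $\beta$ and the norm of $b$, we can repeat the argument on consecutive
intervals. \qed

\subsection{Proof of Theorem \ref{th:main}, Part a), for $\alpha<2/3$, and of Theorem \ref{th:newton}, Part a)}

If \eqref{eq:cond} holds with $\alpha<2/3$, then $\alpha>1/2$, and we can decrease $\beta$ until
$1/\alpha+1/\beta=2$. So it remains to treat two cases:
\begin{itemize}
\item[(I)] $b\in\Cc^{\alpha,\beta}$ with $1/\alpha+1/\beta=2$ and $\beta>2$;
\item[(II)] $b=F(t,x)$ is bounded and satisfies \eqref{eq:besov}.
\end{itemize}
For $\eps\in\,]0,1/2]$, let $b_\eps$ be the convolution of $b$ in $v$ and in $x$ with a standard
mollifier supported in the ball of radius $\eps$. In both cases $|\nabla_vb_\eps|\le L$ for some
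constant $L$. Let $Z^*$ denote the solution of \eqref{eq:sde} with $b=0$ and initial point
$z=(v_0,x_0)$.

\begin{lemma}[\bf Averaging]\label{lem:aver}
In cases {\rm(I)} and {\rm(II)}, for $t\in\,]0,1]$,
\begin{equation}\label{eq:aver}
 E\Big|\int_t^1\nabla_xb_\eps(s,Z^*_s)\,ds\Big|^2\le\frac Ct\log\frac1\eps,\qquad
 E\int_0^1|b-b_\eps|^2(s,Z^*_s)\,ds\le C\eps^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
We start with the second bound. In case (I), $|b-b_\eps|\le C\eps^{1/2}$. In case (II), the position
at time $s$ is Gaussian with covariance $s^3I/3$. We cover $\R^d$ with balls of radius $s^{3/2}$ and
use \eqref{eq:besov}. This bounds the expectation at time $s$ by $C\min\{1,\eps s^{-3/2}\}$, whose
integral is at most $C\eps^{2/3}$. We prove the first bound in three steps.

\medskip\noindent\emph{Step 1: intrinsic rescaling.}
By a dyadic decomposition of $[t,1]$ and Minkowski's inequality, it suffices to bound the second
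moment of the integral over $[t,r]$ by $Cr^{-1}\log(1/\eps)$, whenever $r/2\le t\le r\le1$. The function
\[
 b^{(r)}(s,v,x)=b\big(rs,\ v_0+r^{1/2}v,\ x_0+rsv_0+r^{3/2}x\big)
\]
satisfies (I) or (II) with the same constants as $b$. By Brownian scaling, the integral over $[t,r]$
has the law of $r^{-1/2}I$, where
\[
 I=\int_{t/r}^1\nabla_x\big(b^{(r)}*\varphi\big)(s,Z^\circ_s)\,ds .
\]
Here $Z^\circ$ is the process without drift started at the origin, and $\varphi$ is the mollifier with radii
$\eps r^{-1/2}$ in $v$ and $\eps r^{-3/2}$ in $x$. We must show that $E|I|^2\le C\log(1/\eps)$. If
$\eps r^{-3/2}\ge1$, then $|I|\le C$. So we assume that both radii lie in $[\eps,1]$.

\medskip\noindent\emph{Step 2: localization.}
Let $\chi(\cdot-q)$, $q\in\Zb^{2d}$, be the product partition of unity built from $\chi_0$. Set
$g_q=\chi(\cdot-q)\,b^{(r)}$ and $f_q=g_q*\varphi$. Denote by $(\nu,\kappa)$ the Fourier variables
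dual to $(v,x)$, and let
\[
 m(\nu,\kappa)=|\kappa|^{2\alpha}+|\nu|^{2\beta}\ \text{ in case (I)},\qquad
 m(\nu,\kappa)=|\kappa|(1+|\nu|^2)\ \text{ in case (II)}.
\]
We claim that, uniformly in $q$, $s$, $\nu$ and $\kappa\ne0$,
\begin{equation}\label{eq:weight}
 \int_\R\frac{|\kappa|^2\,du}{m(\nu-u\kappa,\kappa)}\le C,\qquad
 \int_{\R^{2d}}m\,|\widehat{f_q}(s,\cdot)|^2\le C\log\frac1\eps .
\end{equation}
The first integral is at most $C|\kappa|^{1-2\alpha+\alpha/\beta}=C$ in case (I), and at most $\pi$ in
case (II).

For the second one, note that $g_q(s,\cdot)$ is bounded and supported in a cube of fixed size. In
case (I), its differences of step $y$ in $x$ have $L^2$ norm at most $C|y|^\alpha$. Its differences of
order $\lceil\beta\rceil$ and step $y$ in $v$ have $L^2$ norm at most $C|y|^\beta$. By Plancherel's
theorem, for $R\ge1$,
\[
 \int_{R\le|\kappa|\le2R}|\kappa|^{2\alpha}|\widehat{g_q}|^2+\int_{R\le|\nu|\le2R}|\nu|^{2\beta}|\widehat{g_q}|^2\le C .
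\]
In case (II), $g_q$ is a smooth bump in $v$ times a function of $x$ whose differences have $L^2$ norm
at most $C|y|^{1/2}$. Hence $\int_{R\le|\kappa|\le2R}m|\widehat{g_q}|^2\le C$. In both cases we sum over
dyadic $R$. The factor $\widehat\varphi$ is bounded and decays rapidly for $R\ge1/\eps$, so the sum is
at most $C\log(1/\eps)$. This proves \eqref{eq:weight}.

\medskip\noindent\emph{Step 3: averaging over the velocity.}
For $s\ge1/2$, put $u=s-1/2$ and write
\[
 Z^\circ_s=(v,x+uv)+G_s,\qquad (v,x)=Z^\circ_{1/2}.
\]
The continuous Gaussian process $G$ is independent of $Z^\circ_{1/2}$. For a fixed path of $G$, define
\[
 I_q(v,x)=\int_{t/r}^1\nabla_xf_q\big(s,(v,x+uv)+G_s\big)\,ds .
\]
Then
\[
 |\widehat{I_q}(\nu,\kappa)|\le\int_{1/2}^1|\kappa|\,\big|\widehat{f_q}(s,\nu-u\kappa,\kappa)\big|\,ds .
\]
We apply the Cauchy--Schwarz inequality with the weight $m(\nu-u\kappa,\kappa)$ and integrate in
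$(\nu,\kappa)$. By \eqref{eq:weight}, $\|I_q\|_{L^2}^2\le C\log(1/\eps)$ for every path of $G$.

If $I_q(v,x)\ne0$, then $|q|\le C+2|(v,x)|+\sup_s|G_s|$. At such points the Gaussian density of
$Z^\circ_{1/2}$ is at most $Ce^{-2|(v,x)|}\le Ce^{-|q|}e^{\sup_s|G_s|}$. Consequently
\[
 E|I_q(Z^\circ_{1/2})|^2\le Ce^{-|q|}\log(1/\eps).
\]
Since $I=\sum_qI_q(Z^\circ_{1/2})$, Minkowski's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of pathwise uniqueness in cases {\rm(I)} and {\rm(II)}]
For $\theta\in[0,1]$, the process $Z^\theta=\theta Z+(1-\theta)\tilde Z$ solves \eqref{eq:sde} with
$b$ replaced by an adapted process bounded by $\sup|b|$. By Girsanov's theorem and the
Cauchy--Schwarz inequality, every non-negative measurable functional $\Psi$ satisfies
\begin{equation}\label{eq:girsanov}
 E[\Psi(Z^\theta)]\le C\,E[\Psi(Z^*)^2]^{1/2}.
\end{equation}
Set
\begin{gather*}
 H_t=\int_t^1\!\int_0^1\nabla_xb_\eps(s,Z^\theta_s)\,d\theta\,ds,\qquad h_t=|H_t|+L,\qquad
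 J_\eps=\Big(\int_0^1t^{1/2}h_t^2\,dt\Big)^{1/2},\\
 R_\eps=\int_0^1\big(|b-b_\eps|(s,Z_s)+|b-b_\eps|(s,\tilde Z_s)\big)ds .
\end{gather*}
Minkowski's inequality in $\theta$, together with \eqref{eq:girsanov} and \eqref{eq:aver}, gives
\begin{equation}\label{eq:moments}
 E[J_\eps]\le C\sqrt{\log(1/\eps)},\qquad E[R_\eps]\le C\eps^{1/3}.
\end{equation}

By the fundamental theorem of calculus in $\theta$,
\[
 \big|b_\eps(s,Z_s)-b_\eps(s,\tilde Z_s)+\dot H_s\xi_s\big|\le L|\eta_s|
\]
for almost every $s$. Since $\xi_0=0$ and $\dot\xi=\eta$, an integration by parts gives
$\int_0^t\dot H_s\xi_sds=H_t\xi_t-\int_0^tH_s\eta_sds$. Therefore
\[
 |\eta_t|\le h_t\,\phi_1(t)+\phi_2(t),\qquad \phi_1(t):=\int_0^t|\eta_s|\,ds,\qquad
 \phi_2(t):=R_\eps+\int_0^th_s|\eta_s|\,ds .
\]
Let $\mu_t=(1+J_\eps)t^{-1/2}$ and $\phi=\mu\phi_1+\phi_2$. Then $\phi(0^+)=R_\eps$. As $\mu$ is
decreasing,
\[
 \dot\phi\le(\mu+h)|\eta|\le(\mu+h)\Big(\frac h\mu+1\Big)\phi\le2\Big(\mu+\frac{h^2}\mu\Big)\phi .
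\]
Gronwall's lemma now yields
\[
 \int_0^1|\eta_s|\,ds\le\phi(1)\le R_\eps\,e^{6(1+J_\eps)} .
\]
By \eqref{eq:moments}, with probability tending to $1$ as $\eps\to0$ we have
$R_\eps\le\eps^{1/6}$ and $J_\eps\le(\log(1/\eps))^{3/4}$. So the right-hand side tends to $0$ in
probability. Hence $\eta=\xi=0$ almost surely.
\end{proof}

\appendix

\section{A small ball estimate for martingales}\label{app:mart}

Polynomial bounds of the following kind are known, see \cite{GPZ} and the references there. We include
a proof of the form that we use.

\begin{lemma}\label{lem:small}
Let $M_m=\sum_{j<m}\Delta_j$, $0\le m\le N$, be a $(\Gc_m)$-martingale with $|\Delta_j|\le1$. Let $c$
be $\Gc_0$-measurable, and let $\lambda,\eps\in\,]0,1]$ with $\eps^2N\ge2$. Then
\[
 \Pb\Big(|M_N-c|\le\eps\sqrt N,\ \ \Eb[\Delta_m^2\mid\Gc_m]\ge\lambda\ \text{ for all }m<N\Big)\le2\eps^{\lambda/8}.
\]
\end{lemma}

\begin{proof}
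Let $\Delta$ be centered, with $|\Delta|\le1$ and $\Eb[\Delta^2]\ge\lambda$. Let $s\ge2$ and $x\in\R$.
We use the Cauchy--Schwarz inequality, Hoeffding's bound $\Eb[e^{u\Delta}]\le e^{u^2/2}$, and
$e^{-y}\le1-y/2$ on $[0,1]$. They give
\[
 \Eb\Big[e^{-\frac{(x+\Delta)^2}{4s}}\Big]
 \le e^{-\frac{x^2}{4s}}\,\Eb\big[e^{-\frac{x\Delta}s}\big]^{\frac12}\,\Eb\big[e^{-\frac{\Delta^2}{2s}}\big]^{\frac12}
 \le e^{-\frac{x^2}{4s}+\frac{x^2}{4s^2}-\frac\lambda{8s}}
 \le e^{-\frac\lambda{8s}}\,e^{-\frac{x^2}{4(s+2)}} .
\]
Let $O$ be the intersection of the events $\{\Eb[\Delta_m^2\mid\Gc_m]\ge\lambda\}\in\Gc_m$, $m<N$. We
apply the last inequality conditionally on $\Gc_{N-1},\dots,\Gc_0$, starting with $s=\eps^2N$, and obtain
\[
 \Eb\Big[\mathbf 1_O\,e^{-\frac{(M_N-c)^2}{4s}}\Big]\le\exp\Big(-\frac\lambda8\sum_{m=0}^{N-1}\frac1{s+2m}\Big)
 \le\Big(\frac s{s+2N}\Big)^{\lambda/16}\le\eps^{\lambda/8}.
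\]
On the event in the statement, the integrand on the left is at least $e^{-1/4}\ge1/2$.
\end{proof}

\section{Estimates for the Kolmogorov semigroup}\label{app:semi}

Let $\mathbf T_sf(v,x)=E[f(v+W_s,\,x+sv+\int_0^sW_rdr)]$. For $\beta\in\,]0,2/3]$, write $\|f\|$ for
the $\Cc^{2/3,\beta}$ norm of a time-independent function. The following bounds are standard.

\begin{lemma}\label{lem:semi}
For $s\in\,]0,1]$,
\begin{gather}
 \|\nabla_v\mathbf T_sf\|\le Cs^{-1/2}\|f\|,\label{eq:semi1}\\
 |\nabla^2_v\mathbf T_sf|\le Cs^{-1+\beta/2}\|f\|,\qquad |\nabla_x\mathbf T_sf|\le Cs^{-1/2}\|f\|,\qquad
 |\nabla_x\nabla_v\mathbf T_sf|\le Cs^{-1}\|f\|.\label{eq:semi2}
\end{gather}
\end{lemma}

\begin{proof}
Let $(G_1,G_2)=(W_1,\int_0^1W_rdr)$, a non-degenerate Gaussian vector. Differentiating its density, we
find polynomials $p_l$, independent of $(s,v,x)$ and with $E[p_l(G_1,G_2)]=0$, such that
\[
 \nabla_v^l\mathbf T_sf(v,x)=s^{-l/2}E\big[f(v+s^{1/2}G_1,\ x+sv+s^{3/2}G_2)\,p_l(G_1,G_2)\big],\qquad l=1,2 .
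\]
For $l=1$ this gives \eqref{eq:semi1}, because $|sy|^{2/3}\le|y|^\beta$ for $|y|\le1$. For $l=2$ we
subtract $f(v,x+sv)$ inside the expectation and get the first bound in \eqref{eq:semi2}.

Given $G_1$, the vector $G_2$ is Gaussian with covariance $I/12$. So $f$ is convolved in $x$ at scale
$s^{3/2}$, and $|\nabla_x\mathbf T_sf|\le C(s^{3/2})^{2/3-1}\|f\|$. The last bound follows from
$\nabla_x\nabla_v\mathbf T_sf=\nabla_v\mathbf T_{s/2}(\nabla_x\mathbf T_{s/2}f)$ and the formula above
with $l=1$.
\end{proof}

\end{document}
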